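\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem*{theorem*}{Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{situation}[theorem]{Situation}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd\,}
\newcommand{\sExt}{\mathcal{E}xt}
\DeclareMathOperator{\Spec}{Spec}
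\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rk}{rk}

\title{Torsion gerbes and quasi-finite morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct vector bundles on algebraic stacks over a base that is only assumed to have the resolution property. We prove that (1) in positive characteristic, Gabber's Theorem on torsion $\Gm$-gerbes holds over every stack with affine diagonal and the resolution property; and (2) in any characteristic, a stack with finite inertia has the resolution property whenever its coarse space does. The second result comes from an ascent theorem for quasi-finite morphisms that need not be representable.
\end{abstract}
\maketitle

\section{Introduction}
Gabber proved that on a scheme $Y$ with an ample line bundle, the Brauer group $\Br(Y)$ is all of $\Br'(Y)=H^2(Y,\Gm)_{\mathrm{tors}}$ \cite{Gab,dJ}. Equivalently, torsion $\Gm$-gerbes over $Y$ have the \emph{resolution property}: vector bundles generate their quasi-coherent sheaves \cite{EHKV,Tot,Gro}. Kresch and Vistoli used this to treat smooth, generically tame Deligne--Mumford stacks \cite{KV}. Bragg, Hall and Mathur then obtained the following \cite[Thms.~A and B]{BHM}.

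\begin{theorem*}[Bragg--Hall--Mathur]
\textup{(1)} A $\mathbf{G}_a$-gerbe over a quasi-compact algebraic stack with affine diagonal and the resolution property has the resolution property. \textup{(2)} So does a smooth separated Deligne--Mumford stack of finite type over a field, if its coarse space is quasi-projective.
\end{theorem*}

Olander and Olsson extended (2) to mixed characteristic \cite{OO}. Gallardo, Hernandez and Mathur treated gerbes for finite locally free commutative groups over schemes with an ample line bundle \cite{GHM}. Without an ample line bundle, Mathur settled the case of normal tame surfaces \cite{Mat}.

Our first result is the multiplicative counterpart of (1). In positive characteristic it holds for exactly the same bases, which may be singular and have infinite, non-reductive stabilizers.

\begin{maintheorem}\label{A}
Let $Y$ be a quasi-compact algebraic stack with affine diagonal and the resolution property. Suppose that $Y$ is a stack over $\F_p$, or that $Y$ has finite stabilizers. Then $\Br(Y)=\Br'(Y)$, and every torsion $\Gm$-gerbe over $Y$ has the resolution property.
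\end{maintheorem}

Our second result removes from (2) the base field and the assumptions of smoothness, reduced stabilizers and quasi-projectivity.

\begin{maintheorem}\label{B}
Let $X$ be an algebraic stack with finite inertia, of finite presentation over a noetherian scheme. If the coarse moduli space of $X$ has the resolution property, then $X$ has the resolution property and is a global quotient.
\end{maintheorem}

Theorem \ref{B} and the second case of Theorem \ref{A} are instances of one statement. We call a morphism \emph{quasi-finite} if it is of finite type and has discrete fibers and finite relative stabilizers. It need not be representable or flat.

\begin{maintheorem}\label{C}
Let $Y$ be a quasi-compact algebraic stack with affine diagonal, finite stabilizers and the resolution property. If $X\to Y$ is separated, quasi-finite and of finite presentation, then $X$ has the resolution property. Moreover, $X$ carries a vector bundle of positive rank all of whose fibers are multiples of the regular representations of the stabilizers.
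\end{maintheorem}

The plane with doubled origin shows that separatedness is needed, and non-torsion $\Gm$-gerbes show that the relative stabilizers cannot be allowed to be infinite. Bundles as in Theorem \ref{C} were constructed on topological orbispaces by Pardon \cite{Par}.

We prove Theorem \ref{C} by extending a bundle across one stratum at a time. In \S\ref{S:ker} we prescribe a bundle on a punctured neighborhood of the stratum, up to an unwanted summand. In \S\ref{S:ext} we remove that summand by forming an extension of two such bundles. As in \cite[Thm.~C]{BHM}, a local extension class is made global by tensoring with bundles from the base. The difference is that we tensor both ends with the \emph{same} bundle, so that no new summand appears. In characteristic $p$ this can be done for every obstruction class (Proposition \ref{P:kill}). It follows that Azumaya classes descend along affine bundles (Theorem \ref{T:affine}), which reduces the first case of Theorem \ref{A} to torus quotients.

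That descent statement is false in characteristic $0$ (Remark \ref{R:zero}), and we leave the following open.

\begin{question}
Does Theorem \ref{A} hold for stacks with infinite stabilizers in characteristic $0$ or in mixed characteristic?
\end{question}

\section{Regular bundles}
Vector bundles have finite constant rank; we add summands on connected components when needed to arrange this. We write $V^n$ for a direct sum of $n$ copies of $V$, and often omit pullbacks from the notation. A class in $H^2(Y,\Gm)$ lies in $\Br(Y)$ exactly when its gerbe carries a twisted (weight one) vector bundle of positive rank \cite{EHKV,Mat}.

By the Totaro--Gross Theorem \cite{Tot,Gro}, a quasi-compact and quasi-separated stack with affine stabilizers has the resolution property if and only if it is the quotient of a quasi-affine scheme by some $\GL_n$. Its diagonal is then affine, and stacks that are quasi-affine over it also have the resolution property. On a noetherian stack with affine diagonal, bounded below complexes with quasi-coherent cohomology, and the maps between them, can be computed with quasi-coherent sheaves \cite[App.~C]{HNR}.

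\begin{remark}\label{R:two}
Let $M^{-1}\to M^0$ be a map of quasi-coherent sheaves with coherent cokernel $N$, on a noetherian stack with the resolution property. Then it receives a map from a complex of vector bundles $P^{-1}\to P^0$ with the same cokernel. Indeed, choose $P^0\to M^0$ surjecting onto $N$, and then $P^{-1}\to P^0\times_{M^0}M^{-1}$ surjecting onto $\ker(P^0\to N)$.
\end{remark}

Let $G$ be a finite group scheme over a field $k$. Call a representation \emph{free} if it is a sum of copies of the regular representation $k[G]$. Free representations are projective and injective. They are stable under duals, restriction to subgroups, and tensoring with arbitrary representations. If $E^n$ is free for some $n\geq1$, then so is $E$: apply Krull--Schmidt, noting that the injective hull of $k$ occurs once in $k[G]$.

\begin{definition}
A vector bundle on a stack with finite stabilizers is \emph{regular} if its fiber at each geometric point is a free representation of the stabilizer.
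\end{definition}

If two terms of a short exact sequence of vector bundles are regular, then so is the third.

\begin{lemma}\label{L:local}
Let $X$ be a stack with finite inertia whose coarse space $\pi\colon X\to S$ is proper, with $S$ a noetherian scheme. Let $V$ be a vector bundle on $X$.
\begin{enumerate}
\item \'Etale locally on $S$, and globally if $S$ is henselian local, there is a finite flat cover $t\colon T\to X$ by an affine scheme. The bundle $t_*\Orb_T$ is regular.
\item The locus where $V$ is regular is open.
\item If $V$ is regular and $M$ is quasi-coherent, then $\R^i\pi_*\sHom(V,M)=0$ for $i>0$. If also $V\neq0$, then $V\otimes\pi^*\pi_*\sHom(V,M)\to M$ is surjective.
\item Regular bundles of equal rank are isomorphic Zariski locally on $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The cover exists \'etale locally by the Keel--Mori construction \cite[\S6]{R13}. Over a henselian base the \'etale cover can be taken to be finite. Put $F=t_*\Orb_T$, and let $x$ be a geometric point with stabilizer $G$. Then $T\times_XBG$ is a finite scheme, so the projection formula gives $F_x\otimes E\simeq F_x^{\dim E}$ for every representation $E$. Taking $E=k[G]$ shows that $F_x$ is free.

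For (2) and (3) we may assume that $S$ is affine and that $t$ exists. Since $F^\vee\otimes M$ is a $t_*\Orb_T$-module, it has no higher cohomology, and it has sections if $M\neq0$. Thus (3) holds for $F$. Suppose that $V$ is regular at a point $s$. By the Noether--Deuring theorem, $F^{\rk V}$ and $V^{\rk F}$ are isomorphic on the residual gerbe at $s$. As $F$ is projective, this isomorphism lifts to a map over a neighborhood of $s$, which is an isomorphism near $s$. This proves (2) and (3). The same lifting argument, with $V$ in place of $F$, now proves (4).
\end{proof}

For $V$ of rank $n$, let $\St_m(V)$ be the Schur (dual Weyl) module of highest weight $(m-1)(n-1,\dots,1,0)$. It is defined over $\Z$ and has character $\prod_{i<j}(x_i^m-x_j^m)/(x_i-x_j)$. In characteristic $p$ and for $q=p^e$, it is the Steinberg module. We use that $\St_q$ is projective over both $\GL_n(\F_q)$ and the $e$th Frobenius kernel, and that $\St_{q^2}\simeq\St_q\otimes\St_q^{(q)}$; see \cite[II.3, II.10]{Jan} and \cite[Ch.~9]{Hum}.

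\begin{proposition}\label{P:R}
Let $Y$ be the quotient by $\GL_n$ of a quasi-affine scheme of finite type over $\Z$. If $Y$ has finite stabilizers, then some non-zero $\Z$-free representation of $\GL_n$ induces a regular bundle on $Y$.
\end{proposition}
\begin{proof}
Stratify $Y$ by finitely many gerbes with finite inertia over schemes. Regularity is open on each stratum and is preserved by tensoring with any bundle. So it suffices to treat one closed point of a stratum, that is, one finite subgroup scheme $G\subset\GL_{n,k}$ with $k=\overline{\F}_p$.

Choose $q$ such that the $q$-power Frobenius maps $G$ into $\GL_n(\F_q)$. The preimage of $\GL_n(\F_q)$ is an extension of that group by the Frobenius kernel. Hence $P=\St_q\otimes\St_q^{(q)}=\St_{q^2}$ is projective over this preimage, and so over $G$.

Let $K$ be the Grothendieck ring of $G$, tensored with $\mathbf{C}$. The idempotent $e=[k[G]]/|G|$ satisfies $[E]e=(\dim E)e$ for all $E$. Let $V$ be the sum of the standard and trivial representations of $\GL_n$. In the basis of simple modules, multiplication by $[V]$ is a non-negative matrix. It is irreducible, because $k[G]$ is a subquotient of a sum of tensor powers of $V$. By Perron--Frobenius, $n+1$ is a simple eigenvalue.

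Let $\chi\colon K\to\mathbf{C}$ be a homomorphism with $\chi(e)=0$, so that $\chi(V)\neq n+1$. Let $x_0=1,x_1,\dots,x_n\in\mathbf{C}^\times$ have the $\chi(\Lambda^iV)$ as their elementary symmetric functions. Then some $x_i\neq1$. The $q$-power and $q^2$-power Frobenius maps agree on $G$, so the multisets $\{x_i^q\}$ and $\{x_i^{q^2}\}$ agree, and the $x_i$ are roots of unity. For $m$ sufficiently divisible we get $\chi(\St_m(V))=0$ for each of the finitely many $\chi$. Hence some tensor power $M$ of $\St_m(V)$ has class $(\dim M)e$. Since $P$ is projective, $P\otimes E$ depends only on the composition factors of $E$. Thus $(P\otimes M)^{|G|}\simeq P\otimes k[G]^{\dim M}$, and $P\otimes M$ is free.
\end{proof}

\section{Kernels}\label{S:ker}
In this section and the next we work in the following setting.

\begin{situation}\label{Sit}
Let $Y$ be of finite type over $\Z$, with finite stabilizers and the resolution property. Let $R\neq0$ be a regular bundle on $Y$ (Proposition \ref{P:R}). Let $f\colon X\to Y$ be proper with finite diagonal, and assume that it becomes a coarse space morphism after every flat base change to a scheme. Let $j\colon U\to Y$ be an open substack and let $y$ be a generic point of $Z=(Y\setminus U)_{\mathrm{red}}$. To \emph{shrink} $Y$ is to delete a closed subset of $Z$ not containing $y$.

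By \cite[Thm.~4.1]{HR18}, $Y$ has a representable Nisnevich cover by a stack that admits a finite flat cover by an affine scheme. So after shrinking, $Z$ is irreducible and there is a representable \'etale $Y'\to Y$ that is an isomorphism over $Z$, where $Y'$ has finite diagonal and affine coarse space. Let $S_0$ be the henselization of this coarse space at $y$. Let $S$ be the pullback of $Y'$ to $S_0$, with its flat map $\sigma\colon S\to Y$. Then $S^\circ=\sigma^{-1}(U)$ is the complement of the closed point. Put $X^\circ=X\times_YS^\circ$, and write $M^\circ$ for the pullback of a sheaf $M$ to $S^\circ$ or $X^\circ$.

Both $S$ and $X_S$ have coarse space $S_0$. Fix a regular bundle $F\neq0$ on $X_S$ and a finite flat cover $t\colon T\to S$ by a semi-local affine scheme. Replacing $R$ and $T$ by multiples, Lemma \ref{L:local} gives
\begin{equation}\label{E:absorb}
R_S\simeq R_S^\vee\simeq t_*\Orb_T,\qquad R_S\otimes E\simeq R_S^{\rk E},\qquad F\otimes E'\simeq F^{\rk E'}
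\end{equation}
for all vector bundles $E$ on $S$ and $E'$ on $X_S$.
\end{situation}

For the rest of this section, assume that $X^\circ$ is non-empty.

\begin{lemma}\label{L:kernel}
Let $A$ and $B$ be regular bundles on $X_U$ with $\rk A\geq\rk B$, and let $\epsilon>0$. There are vector bundles $E$ and $E'$ on $Y$, of ranks $0<e\leq e'\leq(1+\epsilon)e$, and an exact sequence
\[
0\to V\to A\otimes E'\to B\otimes E\to0.
\]
Given a surjection $\phi\colon A^\circ\to B^\circ$ with kernel $Q$, we can also arrange that
\[
V^\circ\otimes R\simeq\bigl(Q^e\oplus(A^\circ)^{e'-e}\bigr)\otimes R.
\]
\end{lemma}
\begin{proof}
Put $H=f_*\sHom(A,B)$. We first choose a coherent $\bar H\subset j_*H$ with $\bar H|_U=H$. If no $\phi$ is given, any choice will do. Otherwise, take a coherent $L\subset\sigma^*j_*f_*\sEnd A$ that contains the identity and is everything over $S^\circ$. By Lemma \ref{L:local}(3), its image $\phi L\subset\sigma^*j_*H$ is also everything over $S^\circ$. Choose a coherent $H_1\subset j_*H$ with $H_1|_U=H$ and $\phi L\subset\sigma^*H_1$. Set $N=\sigma^*H_1/\phi L$ and $\bar H=\ker(H_1\to\sigma_*N)$. The sheaf $N$ lives on an infinitesimal neighborhood $S_n$ of the closed point of $S$, and $S\times_YS_n=S_n$. By flat base change, $\bar H|_U=H$ and $\sigma^*\bar H=\phi L$.

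Choose a surjection $W_0\to\bar H$ from a vector bundle of rank $d$, and extend it by zero to $W=W_0\oplus\Orb$. Let $E$ and $E'$ be the $m$th and $(m+1)$st divided powers of $W$, where $m$ is so large that $e'/e=1+d/(m+1)\leq1+\epsilon$. Comultiplication $E'\to W\otimes E$ and evaluation give $g\colon A\otimes E'\to B\otimes E$. If $w_0,\dots,w_d$ is a basis of $W$ after some base change, and $w_i$ maps to $g_i\colon A\to B$, then
\[
g(a\otimes w^{[\alpha]})=\sum_{i\,:\,\alpha_i>0}g_i(a)\otimes w^{[\alpha-\delta_i]},
\]
where $\delta_i$ is the $i$th unit vector. Filtering by the exponent of $w_0$ shows:
\begin{enumerate}
\item[$(*)$] if $g_0$ is surjective (resp.\ bijective), then so is the restriction of $g$ to the summand where $\alpha_0>0$.
\end{enumerate}

Let $x$ be a geometric point of $X_U$ with relative stabilizer $G$. By Lemma \ref{L:local}(3), applied over an affine chart of $U$, the fiber of $H$ at $f(x)$ surjects onto $\Hom_G(A_x,B_x)$. This space contains a surjection, as $A_x$ and $B_x$ are free. Lift it to $w$ in the fiber of $W_0$ and take $w_0=(w,1)$. Then $(*)$ shows that $g$ is surjective at $x$. Let $V=\ker g$.

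Suppose that $\phi$ is given. Over $T$ the bundle $W_0$ is free, with basis $w_1,\dots,w_d$ say, and $\phi$ lifts to a section $w$ of it. Take $w_0=(w,1)$. As $T$ is affine, we can write $g_i=\phi h_i$ with $h_i\in\Gamma(T,t^*L)$ and $h_0=1$. So over $X^\circ\times_ST$ we have $g=(\phi\otimes1)h$, where $h\colon A\otimes E'\to A\otimes E$ is built from the $h_i$ by the same formula. By $(*)$, the map $h$ is split surjective with kernel $A^{e'-e}$. Hence $t^*V^\circ\simeq t^*(Q^e\oplus(A^\circ)^{e'-e})$. Apply $t_*$ and \eqref{E:absorb}.
\end{proof}

Let $\mathcal{T}$ be the triangulated subcategory of the derived category of $X^\circ$ generated by the regular bundles. Then $K_0(\mathcal{T})$ is a commutative ring, possibly without unit.

\begin{lemma}\label{L:class}
If $X_U$ has a non-zero regular bundle, then it has a regular bundle $K$ such that $[K^\circ]$ is a positive multiple of $[F^\circ]$ in $K_0(\mathcal{T})$.
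\end{lemma}
\begin{proof}
Let $A$ be the given bundle. We may assume that $A$ and $F$ have the same rank $r$. Put $a=[A^\circ]/r$ and $u=[F^\circ]/r$ in $K_0(\mathcal{T})\otimes\mathbf{Q}$. Then $u^2=u$ by \eqref{E:absorb}. Cover the punctured spectrum of $S_0$ by principal opens $D(g_1),\dots,D(g_c)$ over which $A^\circ\simeq F^\circ$. Clearing denominators gives maps $A^\circ\to F^\circ$, the $i$th of which is invertible over $D(g_i)$. The tensor product of their cones is acyclic, so $(a-u)^c=0$.

Choose $P\in\mathbf{Q}[x]$ with $x^c\mid P$ and $(x-1)^c\mid P-1$. Splitting the ring by the idempotent $u$ shows that $P(a)=u$. So there are non-zero sums $V_1$ and $V_2$ of positive tensor powers of $A$ such that $[V_1^\circ]-[V_2^\circ]=b[F^\circ]$ in $K_0(\mathcal{T})$, with $b>0$.

As $\rk V_1>\rk V_2$, for large $l$ Lemma \ref{L:kernel} gives an exact sequence
\[
0\to V\to V_1^l\otimes E'\to V_2^{l+1}\otimes E\to0
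\]
with $le'\leq(l+1)e$. Let $K=(V\oplus V_1^{(l+1)e-le'})\otimes R$. By \eqref{E:absorb}, we have $[K^\circ]=(l+1)eb(\rk R)[F^\circ]$.
\end{proof}

\begin{proposition}\label{P:approx}
Let $K\neq0$ be a regular bundle on $X_U$. Let $Q$ be a regular bundle on $X^\circ$ with $[Q]\in\Z[K^\circ]$. Then there are a regular bundle $V$ on $X_U$ and an $N\geq1$ such that $V^\circ\simeq(Q\oplus K^\circ)^N\otimes R$.
\end{proposition}
\begin{proof}
Call a regular bundle on $X^\circ$ \emph{good} if it satisfies the conclusion. The zero bundle is good. Consider an exact sequence of regular bundles
\[
0\to Q_1\to(K^\circ)^a\to Q_2\to0.
\]
We claim that $Q_1$ is good if and only if $Q_2$ is. If $B^\circ\simeq(Q_2\oplus K^\circ)^N\otimes R$, put $A=K^{(a+1)N}\otimes R$. There is a surjection $A^\circ\to B^\circ$ with kernel $Q_1^N\otimes R$. Apply Lemma \ref{L:kernel} with $\epsilon=1/(a+1)$. Then
\[
V^\circ\otimes R\simeq\bigl(Q_1^{Ne}\oplus(K^\circ)^n\bigr)^{\rk R}\otimes R
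\]
with $n\leq Ne$. Adding copies of $K\otimes R$ to $V\otimes R$ shows that $Q_1$ is good. For the converse, dualize and use $K^\vee$ in place of $K$.

Let $\mathcal{T}_K\subset\mathcal{T}$ consist of the objects isomorphic to bounded complexes of finite sums of $K^\circ$. We check that it is closed under cones. Let $g_1,\dots,g_c$ generate the maximal ideal of $S_0$. Let $C_n$ be the complex in degrees $0,\dots,c-1$ obtained by deleting the first term of the Koszul cochain complex on $g_1^n,\dots,g_c^n$. Then $\Orb\to C_n$ is a quasi-isomorphism on $X^\circ$, and $\varinjlim C_n$ is the \v{C}ech complex of the $D(g_i)$. So by Lemma \ref{L:local}(3), a derived morphism $P\to P'$ between bounded complexes of sums of $K^\circ$ is represented by a chain map $P\to P'\otimes C_n$. Its cone lies in $\mathcal{T}_K$.

The punctured spectrum of $S_0$ is quasi-affine. Lemma \ref{L:local}(3) therefore shows that every coherent sheaf on $X^\circ$ is a quotient of a sum of copies of $K^\circ$, and that $\Ext^i(Q',-)=0$ on quasi-coherent sheaves for $i\geq c$ and $Q'$ regular. Hence $Q'$ is a summand of a long truncation of a resolution by sums of $K^\circ$. Thus $\mathcal{T}_K$ is dense in $\mathcal{T}$. By Thomason's theorem \cite[Thm.~2.1]{Tho}, an object belongs to a dense triangulated subcategory as soon as its class comes from $K_0$ of that subcategory. So $Q$ is quasi-isomorphic to a bounded complex $P$ of sums of $K^\circ$.

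Choose a quasi-isomorphism of complexes $P'\to P$, where $P'$ consists of finite sums of $K^\circ$ in degrees $\leq0$. Its cone is acyclic and bounded above, so by the claim all cycle sheaves of the cone are good. In very negative degrees these are cycle sheaves of $P'$. Applying the claim in the other direction, along the resolution $P'\to Q$, shows that $Q$ is good.
\end{proof}

\section{Extensions}\label{S:ext}
We remain in Situation \ref{Sit}.

\begin{lemma}\label{L:cd}
Let $M$ be quasi-coherent on $Y$. If $M$ is supported on $Z$, then $H^i(Y,R\otimes M)=0$ for $i>0$. In general, this group vanishes for $i$ greater than some $d$ that does not depend on $M$.
\end{lemma}
\begin{proof}
The infinitesimal neighborhoods of $Z$ are closed substacks of $Y'$, so the first assertion follows from Lemma \ref{L:local}(3). The local cohomology sheaves $\mathcal{H}^i_Z(M)$ vanish beyond a degree independent of $M$, and by the first assertion so do the groups $H^i_Z(Y,R\otimes M)$. Thus a bound $d$ for $U$ gives one for $U\cup Z$. This applies to every proper open substack of $Y$ in place of $U$, so noetherian induction concludes.
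\end{proof}

\begin{lemma}\label{L:factor}
Let $A\to B$ be a map of perfect complexes on $Y$, where $A$ has Tor-amplitude in degrees $\geq0$ and $B$ in degrees $\leq0$. Then it factors through a vector bundle.
\end{lemma}
\begin{proof}
Represent the cone by a bounded complex $P$ of vector bundles, with stupid truncations $P^{\geq0}$ and $P^{<0}$. Let $V$ be the fiber of $B\to P\to P^{<0}$. Then $V$ has Tor-amplitude in degrees $\leq0$. The map $A\to B$ factors through $V$, and there is a triangle $A\to V\to P^{\geq0}$. So $V$ also has Tor-amplitude in degrees $\geq0$.
\end{proof}

\begin{proposition}\label{P:unit}
Let $C=[C^{-1}\to C^0]$ be a complex of vector bundles on $Y$ with cokernel $\Orb_{Z'}$, where $Z'$ is a thickening of $Z$. There are a regular bundle $W\neq0$ on $Y$ and a class in $H^0(Y,C\otimes\sEnd W)$ whose image in $\Gamma(Z',\sEnd W)$ is invertible.
\end{proposition}
\begin{proof}
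For a vector bundle $E$, let $I_k(E)$ be the image of $H^0(Y,C^{\otimes k}\otimes E)$ in $\Gamma(Z',E)$. This is an additive functor of $E$. The sheaves $\mathcal{H}^{-i}(C^{\otimes k})$ are supported on $Z$ for $i\neq k$. By Lemma \ref{L:cd} and the hypercohomology spectral sequence, $I_k(\sEnd R)$ contains the identity for all $k\geq d$. So it suffices to show that if $I_{2k}(\sEnd W)$ contains an invertible element $\phi$, then $I_k(\sEnd(W\otimes\Lambda^*V))$ contains one for some vector bundle $V$.

A lift of $\phi$ is a map $(C^{\otimes k})^\vee\to C^{\otimes k}\otimes\sEnd W$. By Lemma \ref{L:factor} it factors through a vector bundle $V$. The two factors give $v\in I_k(V)$ and $b\in I_k(V^\vee\otimes\sEnd W)$ with $b(v)=\phi$. On $(W\otimes\Lambda^*V)|_{Z'}$, let $\varepsilon$ be exterior multiplication by $v$, and let $\iota$ be contraction with $b$:
\[
\iota(w\otimes v_1\wedge\dots\wedge v_l)=\sum_i(-1)^{i-1}b(v_i)w\otimes v_1\wedge\dots\wedge\widehat{v_i}\wedge\dots\wedge v_l.
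\]
These operators depend linearly on $v$ and $b$, so $\varepsilon+\iota\in I_k(\sEnd(W\otimes\Lambda^*V))$. We have $\varepsilon^2=0$ and $\varepsilon\iota+\iota\varepsilon=\phi\otimes1$. Thus $(\varepsilon+\iota)^2=\phi\otimes1+\iota^2$. Since $\iota^2$ lowers the exterior degree, this is block triangular with invertible diagonal.
\end{proof}

\begin{proposition}\label{P:ext}
Let $A$ and $B$ be regular bundles on $X_U$, and let $Q$ be an extension of $B^\circ$ by $A^\circ$. After shrinking $Y$, there are a vector bundle $W\neq0$ on $Y$ and an extension $V$ of $B\otimes W$ by $A\otimes W$ such that $V^\circ\simeq Q\otimes W$.
\end{proposition}
\begin{proof}
Put $H=f_*\sHom(B,A)$. By Lemma \ref{L:local}(3), $Q$ is given by a class $\theta\in H^1(S^\circ,H^\circ)$. This induces a section of $\sigma^*\R^1j_*H$. As $\R^1j_*H$ is supported on $Z$, after shrinking this section comes from a map $\bar\theta\colon\Orb_{Z'}\to\R^1j_*H$, for some thickening $Z'$ of $Z$. Represent $\tau_{\leq0}(\R j_*H[1])$ by a two-term complex and pull it back along $\bar\theta$. Remark \ref{R:two} then gives a complex $C$ as in Proposition \ref{P:unit}, with a map $C\to\R j_*H[1]$ inducing $\bar\theta$.

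We obtain a regular bundle $W$, an automorphism $\phi$ of $W|_{Z'}$, and a class
\[
\Theta\in H^1(U,H\otimes\sEnd W)=\Ext^1(B\otimes W,A\otimes W)
\]
with image $\bar\theta\otimes\phi$ in $\Gamma(Y,\R^1j_*H\otimes\sEnd W)$. As $W_S$ is projective and $S$ is local, $\phi$ lifts to an automorphism $\tilde\phi$ of $W_S$. Lemma \ref{L:local}(3) and the Leray spectral sequence give
\[
H^1(S^\circ,H^\circ\otimes\sEnd W)=\Gamma(S,\sigma^*\R^1j_*H\otimes\sEnd W).
\]
Hence $\Theta^\circ=\theta\otimes\tilde\phi$. This is the pushout of the extension $Q\otimes W$ along the automorphism $1\otimes\tilde\phi$ of $A^\circ\otimes W$, so its middle term is $Q\otimes W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By the Totaro--Gross Theorem and noetherian approximation \cite[Thm.~C, App.~B]{R15}, we may assume that $Y$ is of finite type over $\Z$. The relative coarse space of $X\to Y$ \cite[Thm.~3.1]{AOV} is representable, separated and quasi-finite over $Y$, hence quasi-affine over $Y$. Replacing $Y$ by it, we may assume that $f\colon X\to Y$ is as in Situation \ref{Sit}. It suffices to find a regular bundle $V\neq0$ on $X$. Indeed, a coherent sheaf $M$ is then a quotient of $V\otimes f^*f_*\sHom(V,M)$, and $f_*\sHom(V,M)$ is a quotient of a vector bundle.

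Let $U\subset Y$ be a maximal open substack such that $X_U$ has a regular bundle of positive rank. Suppose that $U\neq Y$, and adopt the notation of Situation \ref{Sit}. We claim that there are regular bundles $V$ on $X_U$ and $F'$ on $X_S$, of the same positive rank, with $V^\circ\simeq F'^\circ$.

This is clear if $X^\circ$ is empty. Otherwise take $K$ as in Lemma \ref{L:class}, and replace $F$ by a multiple so that $[K^\circ]=[F^\circ]$. Since $F^\circ\simeq(F^\circ)^\vee$ generates the coherent sheaves on $X^\circ$, there are exact sequences of regular bundles
\[
0\to Q_1\to(F^\circ)^a\to K^\circ\to0,\qquad0\to K^\circ\to(F^\circ)^b\to Q_2\to0.
\]
Both $[Q_i]$ lie in $\Z[K^\circ]$. Proposition \ref{P:approx} gives regular bundles $A$ and $B$ on $X_U$ with
\[
A^\circ\simeq(Q_1\oplus K^\circ)^N\otimes R,\qquad B^\circ\simeq(K^\circ\oplus Q_2)^N\otimes R,
\]
where we may take the same $N$. Adding the two sequences shows that $(F^\circ)^{(a+b)N}\otimes R$ is an extension of $B^\circ$ by $A^\circ$. Proposition \ref{P:ext} now proves the claim, with $F'=F^{(a+b)N}\otimes R\otimes W$.

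After further shrinking, $F'$ spreads out to a regular bundle over an \'etale neighborhood $Y''\to Y$ of $Z$, and the isomorphism spreads out over $Y''\times_YU$. Gluing along this neighborhood \cite[Thm.~B]{R11} gives a regular bundle over $U\cup Z$. This contradicts the maximality of $U$.
\end{proof}

\section{Affine bundles in positive characteristic}
In this section $Y$ is of finite type over $\F_p$, with affine diagonal and the resolution property. Its stabilizers are arbitrary.

The next proposition replaces Proposition \ref{P:unit}. Its second step uses Sch\"appi's Theorem in the manner of \cite{BHM}: if $u\colon T\to Y$ is flat and $T$ is affine, then $u_*\Orb_T$ is a filtered colimit of vector bundles (\cite{Sch}, \cite[Thm.~3.1]{BHM}). Its last step uses Steinberg modules as Haboush did \cite{Hab}.

\begin{proposition}\label{P:kill}
Let $M$ be quasi-coherent on $Y$ and let $\xi\in H^2(Y,M)$. There is a vector bundle $W\neq0$ such that $\xi\otimes1=0$ in $H^2(Y,M\otimes\sEnd W)$.
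\end{proposition}
\begin{proof}
We may assume that $Y$ is connected. By Remark \ref{R:two}, we may also assume that $\xi$ is the class of an exact sequence of vector bundles
\[
0\to M\to A\to P\xrightarrow{v}\Orb\to0.
\]

\emph{Step 1.} Consider the Koszul algebra $\Lambda^*A\otimes\Sym^*P=\bigoplus_d\mathcal{K}_d$, where
\[
\mathcal{K}_d=[\Lambda^dA\to\dots\to A\otimes\Sym^{d-1}P\to\Sym^dP]
\]
ends in degree $0$. Splitting the sequence locally shows that $\mathcal{H}^{-i}(\mathcal{K}_d)=\Lambda^iM$ for $0\leq i\leq d$. In particular, $\mathcal{H}^0$ of the algebra is a polynomial ring $\Orb[z]$. The hypercohomology spectral sequence is graded commutative and its differentials are derivations. So if an element of $E^{0,0}$ survives to some page, then its $p$th power survives to the next. There are only finitely many rows, so $z^q$ is a permanent cycle for some power $q$ of $p$. That is, some $\kappa\in H^0(Y,\mathcal{K}_q)$ maps to $1\in\Gamma(Y,\Orb)$.

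\emph{Step 2.} Let $u\colon T\to Y$ be a smooth cover by an affine scheme, and write $\mathcal{B}=u_*\Orb_T=\varinjlim E_\lambda$ with $E_\lambda$ vector bundles. We may assume that the unit lifts compatibly to the $E_\lambda$. These lifts vanish nowhere, since $u$ is faithfully flat. Pushing out along $A\subset A\otimes E_\lambda$ gives exact sequences of vector bundles
\[
0\to M\to A\otimes E_\lambda\to P_\lambda\xrightarrow{v}\Orb\to0,
\]
each with class $\xi$. Let $P_\infty=\varinjlim P_\lambda$, and let $\mathcal{K}_{q,\infty}$ be the colimit of the corresponding complexes $\mathcal{K}_q$. Its term in degree $-i$ is $\Lambda^i(A\otimes\mathcal{B})\otimes\Sym^{q-i}P_\infty$.

For $1\leq i\leq q$, let $Y_i$ be the spectrum over $Y$ of the symmetric tensors in $\mathcal{B}^{\otimes i}$. The $i$-fold fiber product of $T$ over $Y$ is an affine scheme, and it is finite and surjective over $Y_i$. So $Y_i$ is of finite type with finite diagonal, and its coarse space is affine by Chevalley's Theorem. As $Y_i\to Y$ is affine, Proposition \ref{P:R} gives a bundle $R\neq0$ on $Y$ that is regular on every $Y_i$.

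Since $A\otimes\mathcal{B}$ is flat, $\Lambda^i(A\otimes\mathcal{B})$ is the image of the antisymmetrizer on its $i$th tensor power. It is thus a module over the symmetric tensors, that is, a pushforward from $Y_i$. By Lemma \ref{L:local}(3), the terms of $\mathcal{K}_{q,\infty}\otimes\sEnd R$ in negative degrees have no higher cohomology. Hence the image of $\kappa\otimes1$ in $H^0(Y,\mathcal{K}_{q,\infty}\otimes\sEnd R)$ comes from a section of the term in degree $0$. We obtain, for some $\lambda$, a section $g$ of $\Sym^qP_\lambda\otimes\sEnd R$ with $v(g)=1_R$. Replace $P$ by $P_\lambda$. Then $h=\det g$ is a section of $\Sym^dP$, with $d=q\rk R$, such that $v(h)=1$.

\emph{Step 3.} Let $G=\GL_{\rk P}$ over $\F_p$. Triples $(P,v,h)$ with $v(h)=1$ are classified by a stack $[\Spec D/G]$, on which the universal $v$ is surjective. The obstruction to splitting it lies in $H^1(G,N)$ for a rational $G$-module $N$, and comes from a finite-dimensional submodule $N_0$. For $q'$ a large power of $p$, the module $N_0\otimes\St_{q'}$ has a good filtration, by the tensor identity and Kempf vanishing. As $\St_{q'}$ is a Weyl module, $\Ext^1_G(\St_{q'},N_0\otimes\St_{q'})=0$ \cite[II.4.13]{Jan}. So for $W=\St_{q'}(P)$, the identity section of $\sEnd W$ lifts along $v$ to $P\otimes\sEnd W$. The composite of $v$ with $\xi\colon\Orb\to M[2]$ is zero, and therefore $\xi\otimes1=0$.
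\end{proof}

\begin{theorem}\label{T:affine}
Let $Y'\to Y$ be a flag bundle, or a torsor under a vector bundle. If $\alpha\in H^2(Y,\Gm)$ pulls back to a class in $\Br(Y')$, then $\alpha\in\Br(Y)$.
\end{theorem}
\begin{proof}
Let $F\neq0$ be an $\alpha$-twisted vector bundle on $Y'$. For a flag bundle, push forward a sufficiently positive twist of $F$. A torsor under a vector bundle becomes a tower of torsors under line bundles over a flag bundle of $Y$, and every stack in the tower has the resolution property. So we may assume that $Y'$ is a torsor under a line bundle. There is then an exact sequence
\[
0\to\Orb\xrightarrow{s}E\to L\to0,
\]
with $L$ a line bundle, such that $Y'$ is the locus $s\neq0$ in $\pi\colon\operatorname{Proj}\Sym^*E\to Y$. Extend $F$ to a coherent twisted sheaf $\bar F$ on this $\mathbf{P}^1$-bundle without $s$-torsion.

Work for a moment over a smooth affine cover $\Spec C\to Y$ on which $\alpha$ is trivial and $E$ has a basis $s,t$. Put $x=t/s$. Then $F$ is a summand of $C[x]^r$ for some $r$. Clearing denominators, we see that for large $m$ the map $s^{2m}\colon\bar F(-m)\to\bar F(m)$ factors through $\Orb(-1)^r$. Hence $\R\pi_*(s^{2m})$ is zero in the derived category of $C$. It is also injective on $\pi_*$ and surjective on $\R^1\pi_*$. Thus $\pi_*\bar F(-m)=0$ and $\R^1\pi_*\bar F(m)=0$.

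Let $q\geq2m$ be a power of $p$. Then
\[
A=\R\pi_*\bar F(m)\quad\text{and}\quad B=\R\pi_*\bar F(m-q)[1]
\]
are coherent twisted sheaves on $Y$. Multiplication gives a map $\Sym^qE\to\sExt^1(B,A)$, which kills $s^q$. The Frobenius pullback $E^{(q)}\subset\Sym^qE$ is an extension of $L^{\otimes q}$ by $\Orb s^q$. So we obtain a global section $\theta$ of $\sExt^1(B',A)$, where $B'=B\otimes L^{\otimes q}$. Over $C$, this section is the class of multiplication by $t^q$. The corresponding extension is the pushforward of the cone of $t^q$, namely $F/x^qF$. This is a projective $C$-module of rank $q\rk F$.

The obstruction to lifting $\theta$ to $\Ext^1(B',A)$ is a class $\xi\in H^2(Y,\sHom(B',A))$; note that this sheaf is untwisted. Choose $W$ as in Proposition \ref{P:kill}. Then $\theta\otimes1_W$ lifts to an extension of $B'\otimes W$ by $A\otimes W$. Over $C$ this extension is isomorphic to $(F/x^qF)\otimes W$, so it is a twisted vector bundle of positive rank.
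\end{proof}

\begin{remark}\label{R:zero}
Theorem \ref{T:affine} fails in characteristic $0$. Let $Y_0$ be a projective variety over $\mathbf{Q}$ with a non-zero class $\xi\in H^2(Y_0,\Orb)$. On $Y_0\times\Spec\mathbf{Q}[\epsilon]/(\epsilon^2)$, the class $1+\epsilon\xi$ is not torsion, so it is not in the Brauer group. But it vanishes on any vector bundle torsor with affine total space.
\end{remark}

\section{Applications}
\subsection{Torus quotients}
The remaining input for Theorem \ref{A} follows from the affine case of Gabber's Theorem by extracting roots.

\begin{proposition}\label{P:torus}
Let $Y=[\Spec A/T]$, where $A$ is of finite type over $\F_p$ and $T$ is a split torus. Then $\Br(Y)=\Br'(Y)$.
\end{proposition}
\begin{proof}
Let $\Lambda$ be the character group of $T$, and let $a_1,\dots,a_N$ be homogeneous generators of $A$. Put $A^{(m)}=A[z_1,\dots,z_N]/(z_i^m-a_i)$. Grade it by giving $z_i$ the original degree of $a_i$, so that the degrees on $A$ are multiplied by $m$. Let $Y^{(m)}=[\Spec A^{(m)}/T]$. The map $Y^{(m)}\to Y$ is a finite flat cover followed by a $T[m]$-gerbe, and every character of $T[m]$ is realized by a line bundle on this gerbe. Tensoring with the sum of these line bundles and pushing forward preserves twisted bundles of positive rank. So, to show that a class $\alpha$ with $n\alpha=0$ lies in $\Br(Y)$, we may replace $Y$ by $Y^{(m)}$ as often as we wish.

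Let $\pi\colon Y\to Y_0=\Spec A^T$, and let $y$ be a geometric point of $Y_0$. Over the strict henselization at $y$, the ring $A$ has a unique maximal homogeneous ideal. Let $\Lambda_y$ be generated by the degrees of the $a_i$ outside this ideal. The residual gerbe at the closed point is $BT_y$, where $T_y$ has character group $\Lambda/\Lambda_y$. By the graded Nakayama lemma, $\mathcal{P}=\R^1\pi_*\Gm$ is the quotient of the constant sheaf $\Lambda$ with stalks $\Lambda/\Lambda_y$. Passing to $Y^{(m)}$ does not change the $\Lambda_y$. So the corresponding sheaf for $Y^{(m)}$ is the inverse image of $\mathcal{P}$, and pullback of line bundles is multiplication by $m$ on it.

Next, $(\R^2\pi_*\Gm)_y\to H^2(BT_y,\Gm)$ is injective. Indeed, a trivialization of a $\Gm$-gerbe over $BT_y$ extends to all infinitesimal neighborhoods, since they have no higher coherent cohomology. Over the completed local ring, $Y$ is the quotient of an affine scheme by $T_y$ with a fixed point, so it is coherently complete along $BT_y$ \cite[Thm.~1.3]{AHR}. The formal section of the gerbe is then algebraic by Tannaka duality \cite{HR19}, and Artin approximation gives a section over the strict henselization.

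Choose $m$ killing the torsion in the finitely many groups $\Lambda/\Lambda_y$. The $m$th power map of $T_y$ factors through a torus, and the classifying stack of a torus over a separably closed field has no non-trivial $\Gm$-gerbes. After passing to $Y^{(m)}$, we may therefore assume that $\alpha$ lies in the kernel $J$ of $H^2(Y,\Gm)\to\Gamma(Y_0,\R^2\pi_*\Gm)$. The Leray spectral sequence gives an exact sequence
\[
H^0(Y_0,\mathcal{P})\xrightarrow{\partial}H^2(Y_0,\Gm)\to J\to H^1(Y_0,\mathcal{P}).
\]
The image of $\alpha$ on the right is $n$-torsion, so it dies on $Y^{(n)}$. Thus we may assume that $\alpha=\pi^*\beta$, and then $n\beta=\partial\gamma$ for some $\gamma$. Passing to $Y^{(n)}$ once more, we have $\gamma=n\gamma'$. Now $\beta-\partial\gamma'$ is a torsion class on an affine scheme that pulls back to $\alpha$. It lies in the Brauer group by \cite{Gab}.
\end{proof}

\subsection{Torsion gerbes}
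\begin{proof}[Proof of Theorem \ref{A}]
Let $\alpha\in H^2(Y,\Gm)$ be killed by $n$, and lift it to a $\mu_n$-gerbe $X\to Y$. If $Y$ has finite stabilizers, then Theorem \ref{C} gives a regular bundle $V\neq0$ on $X$. Its weight one summand is a twisted bundle of rank $(\rk V)/n$, so $\alpha\in\Br(Y)$.

Now let $Y$ be a stack over $\F_p$. By the Totaro--Gross Theorem and noetherian approximation, we may assume that $Y=[U/\GL_r]$, with $U$ quasi-affine of finite type over $\F_p$. Let $T\subset B\subset\GL_r$ be the diagonal and upper triangular matrices. Choose $T$-homogeneous functions $s_1,\dots,s_l$ on $U$ whose non-vanishing loci are affine and cover $U$. Following Jouanolou, let $U'\subset U\times\mathbf{A}^l$ be given by $\sum s_it_i=1$, with $\deg t_i=-\deg s_i$. This is an affine scheme. Consider
\[
[U'/T]\to[U/T]\to[U/B]\to Y.
\]
The first map is a torsor under a vector bundle, the second is a tower of torsors under line bundles, and the third is a flag bundle. All of these stacks have affine diagonal and the resolution property. Proposition \ref{P:torus} and Theorem \ref{T:affine} give $\alpha\in\Br(Y)$.

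Finally, let $V\neq0$ be a twisted bundle on the $\Gm$-gerbe of $\alpha$. A sheaf $M$ of weight $i\in\Z$ is a quotient of $V^{\otimes i}\otimes\sHom(V^{\otimes i},M)$, where negative powers are powers of $V^\vee$. The second factor comes from $Y$, so the gerbe has the resolution property.
\end{proof}

This removes the hypothesis on Brauer groups from \cite[Thm.~6.3]{BHM} in positive characteristic.

\begin{corollary}
Let $Y$ be a connected quasi-compact algebraic stack over $\F_p$ with affine diagonal and the resolution property. Every separated, relatively Deligne--Mumford gerbe over $Y$ has the resolution property.
\end{corollary}
\begin{proof}
The cited theorem gives this provided that $\Br(Y')=\Br'(Y')$ for all finite \'etale $Y'\to Y$. That equality holds by Theorem \ref{A}.
\end{proof}

\subsection{Stacks with finite inertia}
\begin{proof}[Proof of Theorem \ref{B}]
By the Keel--Mori Theorem \cite[\S6]{R13}, the coarse space $Y$ is noetherian and $X\to Y$ is proper and quasi-finite. Since $Y$ has the resolution property, its diagonal is affine. So $X$ has the resolution property by Theorem \ref{C}, and it is a global quotient by the Totaro--Gross Theorem.
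\end{proof}

\end{document}
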